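\documentclass[11pt,reqno,letterpaper]{amsart}

\usepackage{amssymb,amsmath,amsthm,amsfonts}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{remark}
\newtheorem{remark}{Remark}

\numberwithin{equation}{section}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\dd}{\,\textup{d}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ent}{Ent}

\begin{document}

\title{On Bergman spaces, dilations, and subharmonic extremizers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the dilation $f(z)\mapsto f(rz)$ is a contraction from the weighted Bergman space $A^p_\alpha$ of the disc to $A^q_\alpha$ exactly when $r\leq\sqrt{p/q}$, for every $\alpha>1$ and all $0<p\leq q<\infty$.
This answers a question going back to Janson (1983), which had been settled when $2\alpha$ is an integer and when $q\geq2$.
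The result also holds on the unit ball of $\mathbb{C}^n$, and it extends to log-subharmonic functions and a wide class of radial measures in every dimension.
\end{abstract}

\maketitle


\section{Introduction}
This paper solves the hypercontractivity problem for the standard weighted Bergman spaces.
For $\alpha>n$ let $\mu_\alpha$ be the probability measure on the unit ball $\mathbb{B}^n\subset\mathbb{C}^n$ whose density is proportional to $(1-|z|^2)^{\alpha-n-1}$. The space $A^p_\alpha$ consists of the holomorphic functions with
\[ \|f\|_{p,\alpha} := \Big(\int_{\mathbb{B}^n} |f|^p \dd\mu_\alpha\Big)^{1/p} < \infty. \]
We write $f_r(z):=f(rz)$ and $\mathbb{D}:=\mathbb{B}^1$.

\begin{theorem}\label{thm:main}
Let $n\geq1$, $\alpha>n$, $0<p\leq q<\infty$, and $0\leq r\leq1$. The inequality
\begin{equation}\label{eq:main}
\|f_r\|_{q,\alpha} \leq \|f\|_{p,\alpha}
\end{equation}
holds for every holomorphic function $f$ on $\mathbb{B}^n$ if and only if $r\leq\sqrt{p/q}$.
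\end{theorem}

The restriction on $r$ is forced by the functions $f(z)=e^{tz_1}$, for which
\begin{equation}\label{eq:test}
\log\|f_r\|_{q,\alpha} = \frac{qr^2}{4\alpha}\,t^2+O(t^4) \quad\text{as } t\to0.
\end{equation}
For $n=1$ the two limiting cases are classical. Weissler \cite{Wei80} proved \eqref{eq:main} for the Hardy spaces, which correspond to $\alpha\to1$, and Janson \cite{Jan83} proved it for the Fock spaces, which correspond to $\alpha\to\infty$ after rescaling.
The problem for the intermediate weights goes back to \cite{Jan83}. It was raised again by Bayart, Brevig, Haimi, Ortega-Cerd\`a, and Perfekt \cite{BBHOP19}, who derived the cases $2\alpha\in\mathbb{N}$ from Beckner's theorem on the Poisson semigroup of the sphere \cite{Bec92}.
Melentijevi\'c \cite{Mel23} then used a theorem of Kulikov \cite{Kul22} to treat all $\alpha>1$ when $q\geq2$, and he obtained partial estimates for $q<2$.
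To our knowledge, the range $q<2$ has remained open on the disc whenever $2\alpha\notin\mathbb{N}$. The difficulty there comes from the zeros of $f$, since for zero-free functions one can change the exponents by taking powers.

\smallskip
Our proof uses neither the complex structure nor the exact form of the weight.
Let $d\geq2$, $0<R_0\leq\infty$, and $\Omega:=\{x\in\mathbb{R}^d : |x|<R_0\}$. Let $\mu$ be a probability measure on $\Omega$ with a smooth, strictly positive, radial density $\rho$. Regarding radial functions also as functions of $|x|$, we put
\[ W(x) := \int_{|x|}^{R_0} s\rho(s)\dd s, \qquad V(x) := \int_{|x|}^{R_0} sW(s)\dd s. \]
A function $g\geq0$ is called \emph{log-subharmonic} if $\log g$ is subharmonic or $g\equiv0$.

\begin{theorem}\label{thm:radial}
Suppose that $W$ and $V$ are finite and that
\begin{equation}\label{eq:cond}
\rho V\leq W^2 \quad\text{on } \Omega.
\end{equation}
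If $0<p\leq q<\infty$ and $0\leq r\leq\sqrt{p/q}$, then every log-subharmonic function $g$ on $\Omega$ satisfies
\begin{equation}\label{eq:radial}
\|g_r\|_{L^q(\mu)} \leq \|g\|_{L^p(\mu)}.
\end{equation}
\end{theorem}

Condition \eqref{eq:cond} says that $V$ is a log-concave function of $|x|^2$. Tail integrals preserve log-concavity, so it holds whenever $\rho$ is a log-concave function of $|x|^2$.
It is an equality for the Gaussian measure, where \eqref{eq:radial} is a theorem of Graczyk, Kemp, and Loeb \cite{GKL10}.
General radial weights on the disc were studied by Baranov, Kayumov, Khammatova, and Khasyanov \cite{BKKK23}, who gave moment conditions for the holomorphic inequality when $p=2$ and $q$ is an even integer.

\smallskip
Combined with Kulikov's theorem, Theorem~\ref{thm:main} also determines when a dilation is a contraction into a space with a faster decaying weight.

\begin{corollary}\label{cor:two}
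Let $1<\alpha\leq\beta$, $0<p,q<\infty$, and $0\leq r\leq1$. We have $\|f_r\|_{q,\beta}\leq\|f\|_{p,\alpha}$ for all holomorphic $f$ on $\mathbb{D}$ if and only if $r^2\leq\beta p/(\alpha q)$.
\end{corollary}

Since the constant in \eqref{eq:main} is $1$, the inequality passes to polydiscs of any dimension.

\begin{corollary}\label{cor:poly}
Let $\alpha>1$ and $0<p\leq q<\infty$. Let $f$ be a holomorphic function on $\mathbb{D}^N$ with values in a complex Banach space, and take all norms with respect to $\mu_\alpha^{\otimes N}$. Then $\|f_r\|_q\leq\|f\|_p$ for $r=\sqrt{p/q}$. If $f$ is a polynomial of total degree at most $m$, then
\begin{equation}\label{eq:poly}
\|f\|_q \leq (q/p)^{m/2}\,\|f\|_p.
\end{equation}
\end{corollary}

Both theorems are proved in Section~\ref{sec:theorem}, through a sharp Sobolev inequality for subharmonic functions.
The step that makes the argument work for all weights and in all dimensions is modeled on Kova\v{c}'s proof of an inequality for the Legendre polynomials \cite{Kov23}. He rules out an unwanted extremum by evaluating a second-order differential equation at that point and using the sign of its zeroth-order coefficient.
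We apply this idea to the Laplacian of the solution of a Legendre-type equation. It shows that an extremizer among subharmonic functions solves the unconstrained Euler--Lagrange equation. Subharmonicity then gives the right sign to an otherwise indefinite term in an integral identity, and the extremizer has to be constant.

The other ingredients have well-known precedents.
Sharp inequalities were derived from the rigidity of extremizers by Rothaus \cite{Rot81} and by Bidaut-V\'eron and V\'eron \cite{BVV91}. Our identity is of the Bakry--\'Emery type \cite{BE85}, and related weighted identities appear in \cite{Ngu14,GHW21}. Invariant cones were used in a variational problem in \cite{BNW12}. The passage from a logarithmic Sobolev inequality to \eqref{eq:radial} is due to Gross \cite{Gro75,Gro99}; see also \cite{GKL10}.

The corollaries are deduced in Section~\ref{sec:corollaries}. Section~\ref{sec:comments} shows that a hypothesis like \eqref{eq:cond} is needed, and it records a version for harmonic functions.


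\section{Proofs of Theorems~\ref{thm:main} and \ref{thm:radial}}
\label{sec:theorem}
We work first on a smaller ball, where the equations are uniformly elliptic. Fix $0<R<R_0$, let $B:=\{|x|<R\}$, and define the measure
\begin{equation}\label{eq:nu}
\textup{d}\nu := \rho\,\mathbf{1}_B\dd x + R^{-1}W(R)\dd S,
\end{equation}
where $S$ is the surface measure on $\partial B$. Multiplying $\rho$ by a constant does not affect \eqref{eq:cond}, so in the three lemmas below we assume that $\nu$ is a probability measure. There $\|\cdot\|_s$ denotes the norm of $L^s(\nu)$.

Put $\tau:=W/\rho$ and $V_R:=V-V(R)$. We have $\nabla W=-x\rho$ and $\nabla V_R=-xW$, so all these functions are smooth on $\overline{B}$. The function $V_R$ is positive in $B$ and vanishes on $\partial B$. By the divergence theorem, every smooth vector field $Y$ on $\overline{B}$ satisfies
\begin{align}
\int x\cdot Y\dd\nu & = \int_B W\dv Y\dd x, \label{eq:parts1} \\
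\int_B W\,x\cdot Y\dd x & = \int_B V_R\dv Y\dd x. \label{eq:parts2}
\end{align}

Set $\delta:=\min\{V(R)/V(0),\,2/d\}>0$ and fix any $\eps$ such that
\begin{equation}\label{eq:eps}
0<\eps<\frac{\delta}{2}, \qquad \eps\max_{\overline{B}}\Delta\tau<1.
\end{equation}
The inner product
\[ \langle u,\phi\rangle_* := \int u\phi\dd\nu + \eps\int_B W\,\nabla u\cdot\nabla\phi\dd x \]
defines an equivalent norm $\|\cdot\|_*$ on $H^1(B)$, boundary values being understood as traces. Since $\eps<1/d$, the exponent $2+\eps$ is subcritical for both the Sobolev and the trace embeddings. Hence $H^1(B)$ embeds compactly in $L^{2+\eps}(\nu)$.
It follows that the formula
\begin{equation}\label{eq:weak}
\langle GF,\phi\rangle_* = \int F\phi\dd\nu \quad\text{for all } \phi\in H^1(B)
\end{equation}
defines a bounded operator $G$ from $L^{(2+\eps)/(1+\eps)}(\nu)$ to $H^1(B)$.

Taking $Y=\phi\nabla y$ in \eqref{eq:parts1}, we recognize \eqref{eq:weak} as the weak form of the following Robin problem for $y=GF$:
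\begin{alignat}{2}
y+\eps\,x\cdot\nabla y-\eps\tau\Delta y & = F & \quad & \text{in } B, \label{eq:interior} \\
y+\eps\,x\cdot\nabla y & = F & & \text{on } \partial B. \label{eq:boundary}
\end{alignat}
If $F\in C^\infty(\overline{B})$, then $y\in C^\infty(\overline{B})$ by linear elliptic theory \cite[Section~6.7]{GT01}. In that case \eqref{eq:interior} extends to $\overline{B}$ by continuity, and comparison with \eqref{eq:boundary} gives
\begin{equation}\label{eq:dirichlet}
\Delta y=0 \quad\text{on } \partial B.
\end{equation}

Let $\mathcal{C}$ be the set of all $u\in H^1(B)$ such that $u\geq0$ and $\Delta u\geq0$ in the sense of distributions. It is a closed convex cone, so it is also weakly closed.

\begin{lemma}\label{lm:cone}
If $u\in\mathcal{C}$, then $G(u^{1+\eps})\in\mathcal{C}$.
\end{lemma}

\begin{proof}
By dilating, mollifying, and adding a small constant, we can approximate $u$ in $H^1(B)$ by strictly positive subharmonic functions from $C^\infty(\overline{B})$. The map $u\mapsto G(u^{1+\eps})$ is continuous from $\mathcal{C}$ to $H^1(B)$, so we may assume that $u$ is such a function. Then $F:=u^{1+\eps}$ is smooth, positive, and subharmonic. Let $y:=GF$.

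Consider a point where $y$ attains its minimum on $\overline{B}$. If it lies in $B$, then $\nabla y=0$ and $\Delta y\geq0$ there. If it lies on $\partial B$, then $x\cdot\nabla y\leq0$ there. In either case \eqref{eq:interior} or \eqref{eq:boundary} gives $y\geq F>0$ at that point. Thus $y$ is positive.

Next, let $v:=\Delta y$. Applying the Laplacian to \eqref{eq:interior}, we obtain
\begin{equation}\label{eq:forv}
-\eps\tau\Delta v + \eps(x-2\nabla\tau)\cdot\nabla v + c\,v = \Delta F, \qquad c:=1+2\eps-\eps\Delta\tau.
\end{equation}
The coefficient $c$ is positive by \eqref{eq:eps}. Suppose that the minimum of $v$ on $\overline{B}$ is negative. By \eqref{eq:dirichlet} it is attained at an interior point, and at that point \eqref{eq:forv} reads
\[ 0\leq\Delta F = -\eps\tau\underbrace{\Delta v}_{\geq0} + \eps(x-2\nabla\tau)\cdot\underbrace{\nabla v}_{=0} + \underbrace{c\,v}_{<0} < 0. \]
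This is impossible, so $\Delta y\geq0$.
\end{proof}

\begin{remark}
For $\rho$ proportional to $(1-|x|^2)^{\beta-1}$ we have
\[ 2\beta\,(\tau\Delta-x\cdot\nabla) = (1-|x|^2)\Delta-2\beta\,x\cdot\nabla. \]
For $d=\beta=1$ this expression is the Legendre operator, from which the differential equation in \cite{Kov23} originates.
\end{remark}

\begin{lemma}\label{lm:rigid}
If $u\in C^\infty(\overline{B})$ is strictly positive and subharmonic, and $u=G(u^{1+\eps})$, then $u$ is constant.
\end{lemma}

\begin{proof}
Denote
\[ v:=\Delta u, \quad z:=x\cdot\nabla u, \quad b:=(1+\eps)\frac{|\nabla u|^2}{u}, \quad \Phi:=\frac{u^{1+\eps}-u}{\eps}. \]
Then $v\geq0$ and $b\geq0$. By \eqref{eq:interior} and \eqref{eq:dirichlet} we have $\Phi=z-\tau v$ on $\overline{B}$ and $v=0$ on $\partial B$. Differentiating the definition of $\Phi$ gives
\[ \nabla\Phi = \Big(1+(1+\eps)\frac{\Phi}{u}\Big)\nabla u. \]
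Therefore \eqref{eq:weak}, with the test function $\phi=\Phi$, becomes
\begin{equation}\label{eq:first}
\int\Phi^2\dd\nu = \int_B W\,\nabla u\cdot\nabla\Phi\dd x = \int_B W\big(|\nabla u|^2+bz-\tau bv\big)\dd x.
\end{equation}
We now compute the left-hand side in another way. We expand the square, use $\rho\tau=W$ and $v|_{\partial B}=0$, and then apply \eqref{eq:parts1} with $Y=z\nabla u$:
\begin{align*}
\int\Phi^2\dd\nu & = \int z^2\dd\nu + \int_B W\big(\tau v^2-2zv\big)\dd x \\
& = \int_B W\big(|\nabla u|^2+x\cdot(D^2u)\nabla u+\tau v^2-zv\big)\dd x.
\end{align*}
Subtracting \eqref{eq:first}, we find that
\begin{equation}\label{eq:second}
0 = \int_B \tau W\,v(v+b)\dd x + \int_B W\,x\cdot X\dd x,
\end{equation}
where $X:=(D^2u)\nabla u-(v+b)\nabla u$.

Introduce the symmetric matrix
\[ M := D^2u-(1+\eps)\frac{\nabla u\otimes\nabla u}{u}, \]
whose trace is $v-b$, and let $|\cdot|$ denote the Hilbert--Schmidt norm. We have
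\[ \nabla b\cdot\nabla u = 2(1+\eps)\frac{\nabla u\cdot(D^2u)\nabla u}{u}-\frac{b^2}{1+\eps}. \]
The third derivatives of $u$ cancel in the divergence of $X$, leaving
\[ \dv X = |D^2u|^2-\nabla b\cdot\nabla u-v(v+b) = |M|^2-\frac{\eps}{1+\eps}b^2-v(v+b). \]
Thus \eqref{eq:parts2} turns \eqref{eq:second} into
\begin{equation}\label{eq:identity}
0 = \int_B \Big((\tau W-V_R)\,v(v+b) + V_R\Big(|M|^2-\frac{\eps}{1+\eps}b^2\Big)\Big)\dd x.
\end{equation}

Hypothesis \eqref{eq:cond} means that $\tau W\geq V$, so
\[ \tau W-V_R\geq V(R)\geq\delta V(0)\geq\delta V_R. \]
Moreover, $|M|^2\geq(v-b)^2/d\geq\delta(v-b)^2/2$. Since $v$ and $b$ are nonnegative, the integrand in \eqref{eq:identity} is at least
\[ V_R\Big(\delta vb+\frac{\delta}{2}(v-b)^2-\eps b^2\Big) \geq V_R\Big(\frac{\delta}{2}-\eps\Big)b^2. \]
By \eqref{eq:eps} this forces $b=0$ in $B$, that is, $\nabla u=0$.
\end{proof}

For a positive function $h$ we write
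\[ \Ent(h) := \int h\log h\dd\nu-\Big(\int h\dd\nu\Big)\log\int h\dd\nu. \]

\begin{lemma}\label{lm:sobolev}
For every $u\in\mathcal{C}$ we have
\begin{equation}\label{eq:sobolev}
\|u\|_{2+\eps}^2 \leq \|u\|_2^2+\eps\int_B W|\nabla u|^2\dd x.
\end{equation}
Consequently, every strictly positive subharmonic $u\in C^\infty(\overline{B})$ satisfies
\begin{equation}\label{eq:lsi}
\Ent(u^2) \leq 2\int_B W|\nabla u|^2\dd x.
\end{equation}
\end{lemma}

\begin{proof}
We need to show that
\[ K := \sup\big\{\|u\|_{2+\eps} : u\in\mathcal{C},\ \|u\|_*=1\big\} \]
equals $1$. Constant functions give $K\geq1$. The embedding is compact and $\mathcal{C}$ is weakly closed, so the supremum is attained at some $u$.

Let $y:=G(u^{1+\eps})$. By Lemma~\ref{lm:cone} we have $y\in\mathcal{C}$, and therefore $\|y\|_{2+\eps}\leq K\|y\|_*$. From \eqref{eq:weak} and H\"older's inequality we get
\[ \langle y,u\rangle_* = K^{2+\eps}, \qquad \|y\|_*^2 = \int u^{1+\eps}y\dd\nu \leq K^{1+\eps}\|y\|_{2+\eps} \leq K^{2+\eps}\|y\|_*. \]
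Hence $\|y\|_*\|u\|_*\leq\langle y,u\rangle_*$. This is the equality case of the Cauchy--Schwarz inequality, so $y=K^{2+\eps}u$. The function $U:=K^{-(2+\eps)/\eps}u$ then satisfies $U=G(U^{1+\eps})$.

In other words, $U$ is a nonzero nonnegative weak solution of the uniformly elliptic problem \eqref{eq:interior}--\eqref{eq:boundary} with the subcritical nonlinearity $F=U^{1+\eps}$. The standard regularity theory for such problems applies \cite{Che84,GT01,Lie13}. Moser iteration shows that $U$ is bounded, and the H\"older and Schauder estimates then give $U\in C^2(\overline{B})$.
By the strong maximum principle, $U>0$ in $B$. At a zero of $U$ on $\partial B$, condition \eqref{eq:boundary} would make the normal derivative vanish, contrary to Hopf's lemma. So $U>0$ on $\overline{B}$, and repeated use of the Schauder estimates gives $U\in C^\infty(\overline{B})$.

By Lemma~\ref{lm:rigid}, the function $U$ is constant. Thus $K=1$, which proves \eqref{eq:sobolev}.
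This inequality holds for all sufficiently small $\eps>0$, and the derivative of $\eps\mapsto\|u\|_{2+\eps}^2$ at $0$ equals $\Ent(u^2)/2$. Letting $\eps\to0$ gives \eqref{eq:lsi}.
\end{proof}

The two theorems now follow quickly.

\begin{proof}[Proof of Theorem~\ref{thm:radial}]
We may assume that $g\not\equiv0$. The function $g^q$ is subharmonic, so its spherical means are nondecreasing. It is therefore enough to take $r=\sqrt{p/q}$.

\smallskip
\emph{Step 1: The inequality for $\nu$.}
Let $h\in C^\infty(\overline{B})$ be strictly positive and log-subharmonic. Then $\sqrt{h}$ is subharmonic and $|\nabla h|^2/h\leq\Delta h$. By \eqref{eq:lsi} and \eqref{eq:parts1},
\begin{equation}\label{eq:strong}
\Ent(h) \leq \frac12\int_B W\frac{|\nabla h|^2}{h}\dd x \leq \frac12\int_B W\Delta h\dd x = \frac12\int x\cdot\nabla h\dd\nu.
\end{equation}
Suppose first that $g$ is smooth and strictly positive on $\overline{B}$. For $s\geq p$ put $r(s):=\sqrt{p/s}$ and $h_s(x):=g(r(s)x)^s$. Differentiation gives
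\begin{equation}\label{eq:gross}
\frac{\textup{d}}{\textup{d}s}\log\|g_{r(s)}\|_s = \frac{1}{s^2\int h_s\dd\nu}\Big(\Ent(h_s)+\frac{s\,r'(s)}{r(s)}\int x\cdot\nabla h_s\dd\nu\Big).
\end{equation}
Since $s\,r'(s)/r(s)=-1/2$, this is nonpositive by \eqref{eq:strong}. Hence
\begin{equation}\label{eq:fornu}
\|g_r\|_{L^q(\nu)}\leq\|g\|_{L^p(\nu)}.
\end{equation}
For a general $g$, radial mollifications of $\log g$ are smooth and subharmonic near $\overline{B}$, and they decrease to $\log g$ at every point. So \eqref{eq:fornu} extends to $g$ by dominated convergence.

\smallskip
\emph{Step 2: Letting $R\to R_0$.}
We return to the original normalization of $\rho$ and write $\nu_R$ for the measure \eqref{eq:nu}. Let $h\geq0$ be subharmonic on $\Omega$. Its spherical means are nondecreasing and $d\geq2$, so
\begin{align*}
\frac{W(R)}{R}\int_{\partial B}h\dd S & = \int_R^{R_0}R^{d-2}s\rho(s)\dd s\int_{\mathbb{S}^{d-1}}h(R\theta)\dd\theta \\
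& \leq \int_R^{R_0}s^{d-1}\rho(s)\int_{\mathbb{S}^{d-1}}h(s\theta)\dd\theta\dd s = \int_{\Omega\setminus B}h\dd\mu.
\end{align*}
Consequently,
\[ \int_B h\dd\mu \leq \int h\dd\nu_R \leq \int_\Omega h\dd\mu, \]
and $\int h\dd\nu_R\to\int h\dd\mu$ as $R\to R_0$. We use this for $h=1$, $h=g^p$, and $h=(g_r)^q$. Passing to the limit in \eqref{eq:fornu}, written for the normalized measures $\nu_R/\nu_R(\overline{B})$, we obtain \eqref{eq:radial}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Necessity follows from \eqref{eq:test}. For sufficiency take $d=2n$, $R_0=1$, and $\beta:=\alpha-n>0$. Up to a common constant factor,
\[ \rho=(1-|x|^2)^{\beta-1}, \qquad W=\frac{(1-|x|^2)^{\beta}}{2\beta}, \qquad V=\frac{(1-|x|^2)^{\beta+1}}{4\beta(\beta+1)}. \]
Thus $\rho V/W^2=\beta/(\beta+1)<1$, and Theorem~\ref{thm:radial} applies to the log-subharmonic function $g=|f|$.
\end{proof}


\section{Proofs of Corollaries~\ref{cor:two} and \ref{cor:poly}}
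\label{sec:corollaries}

\begin{proof}[Proof of Corollary~\ref{cor:two}]
Necessity is again a consequence of \eqref{eq:test}. For sufficiency put $s:=\beta p/\alpha$. Kulikov \cite{Kul22} proved that
\[ \|f\|_{s,\beta}\leq\|f\|_{p,\alpha} \]
for every holomorphic $f$ on $\mathbb{D}$, whenever $1<\alpha\leq\beta$ and $s/\beta=p/\alpha$.
So we only need $\|f_r\|_{q,\beta}\leq\|f\|_{s,\beta}$ for $r^2\leq\min\{1,s/q\}$. If $q\geq s$, this is Theorem~\ref{thm:main}. If $q<s$, it follows from H\"older's inequality and the monotonicity of the integral means.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:poly}]
The norm of a Banach-valued holomorphic function of one variable is log-subharmonic, so Theorem~\ref{thm:radial} gives the first claim for $N=1$. For $N\geq2$ write $z=(z_1,z')$. The one-variable case, Minkowski's inequality with exponent $q/p$, and induction on $N$ give, in this order,
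\begin{align*}
\|f_r\|_q & \leq \big\|\,\|f(z_1,rz')\|_{L^p(z_1)}\big\|_{L^q(z')} \\
& \leq \big\|\,\|f(z_1,rz')\|_{L^q(z')}\big\|_{L^p(z_1)} \leq \|f\|_p.
\end{align*}

Now let $f$ be a polynomial of degree at most $m$ and fix $z$. The expression $\zeta^mf(z/\zeta)$ is a polynomial in $\zeta$, so the $q$-th power of its norm is subharmonic on $\mathbb{C}$. Comparing its means over $|\zeta|=1$ and $|\zeta|=1/r$, we get
\[ \int_0^{2\pi}\|f(e^{i\theta}z)\|^q\dd\theta \leq r^{-mq}\int_0^{2\pi}\|f(re^{i\theta}z)\|^q\dd\theta. \]
Integrating in $z$ and using rotation invariance, we obtain $\|f\|_q\leq r^{-m}\|f_r\|_q$. Together with the first claim this gives \eqref{eq:poly}.
\end{proof}


\section{Comments on other weights and harmonic functions}
\label{sec:comments}
Some restriction on the weight is needed in Theorem~\ref{thm:radial}; see also \cite{BKKK23}. Condition \eqref{eq:cond} detects the exact threshold in the scale of generalized Fock spaces. Namely, for $m>0$ let $\mu$ be the probability measure on $\mathbb{C}$ with density proportional to $e^{-|z|^m}$. We claim that
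\[ \|f_r\|_{L^q(\mu)}\leq\|f\|_{L^p(\mu)}, \qquad r=\sqrt{p/q}, \]
holds for all entire $f$ and all $0<p\leq q<\infty$ if and only if $m\geq2$.

For $m\geq2$ and $\eta>0$, the smooth function $\exp(-(\eta+|z|^2)^{m/2})$ is log-concave in $|z|^2$. We apply Theorem~\ref{thm:radial} to it and let $\eta$ decrease to $0$, using monotone convergence.

Conversely, put $a:=2/m$ and
\[ M_k := \int|z|^{2k}\dd\mu = \frac{\Gamma((k+1)a)}{\Gamma(a)}. \]
For $f(z)=1+tz+t^2z^2/2$ and $r=1/\sqrt{2}$, orthogonality of the monomials gives
\begin{align*}
\|f_r\|_{L^4(\mu)}^4 & = 1+2M_1t^2+M_2t^4+O(t^6), \\
\|f\|_{L^2(\mu)}^4 & = 1+2M_1t^2+\Big(M_1^2+\frac{M_2}{2}\Big)t^4+O(t^6).
\end{align*}
So the inequality requires $M_2\leq2M_1^2$, that is, $\Gamma(3a)\Gamma(a)/\Gamma(2a)^2\leq2$. This ratio equals $2$ at $a=1$, and its logarithmic derivative is
\[ \sum_{k=0}^{\infty}\Big(\frac{4}{k+2a}-\frac{3}{k+3a}-\frac{1}{k+a}\Big) = \sum_{k=0}^{\infty}\frac{2ak}{(k+a)(k+2a)(k+3a)}>0. \]
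Hence $a\leq1$, which means that $m\geq2$.

\smallskip
Lemma~\ref{lm:sobolev} also applies to functions that are merely subharmonic, such as absolute values of harmonic functions. Under the hypotheses on $\mu$ in Theorem~\ref{thm:radial}, every subharmonic $g\geq0$ satisfies
\begin{equation}\label{eq:harmonic}
\|g_r\|_{L^q(\mu)}\leq\|g\|_{L^p(\mu)} \quad\text{for } 2\leq p\leq q<\infty, \quad 0\leq r\leq\sqrt{\frac{p-1}{q-1}}.
\end{equation}
Indeed, after mollifying $g$ and adding a small constant, we may assume that it is smooth and positive on $\overline{B}$. Take $r(s):=\sqrt{(p-1)/(s-1)}$ and $h_s:=(g_{r(s)})^s$ for $s\geq p$. Since $s\geq2$, the function $\sqrt{h_s}$ is subharmonic. We also have
\[ \frac{|\nabla h_s|^2}{h_s}\leq\frac{s}{s-1}\Delta h_s, \]
so \eqref{eq:lsi} and \eqref{eq:parts1} give
\[ \Ent(h_s) \leq \frac{s}{2(s-1)}\int x\cdot\nabla h_s\dd\nu = -\frac{s\,r'(s)}{r(s)}\int x\cdot\nabla h_s\dd\nu. \]
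Thus the derivative \eqref{eq:gross} is again nonpositive, and Step~2 of the proof of Theorem~\ref{thm:radial} completes the proof of \eqref{eq:harmonic}. When $R_0<\infty$, the functions $1+tx_1$ with $t\to0$ show that the range of $r$ is optimal. Estimate \eqref{eq:harmonic} is a counterpart of Beckner's theorem \cite{Bec92} for weighted harmonic Bergman spaces with $p\geq2$.


\end{document}
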